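\documentclass[reqno]{amsart}
\usepackage{geometry,mathtools,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dst}{\mathbb{D}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Prob}{\mathcal{P}}
\newcommand{\ent}{\mathcal{H}}
\newcommand{\dis}{\mathcal{D}}
\newcommand{\act}{\mathcal{A}}
\newcommand{\rate}{\mathcal{I}}
\newcommand{\test}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dn}{\mathrm{d}}
\newcommand{\pxx}{\partial_{xx}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks

\title[Diffusive transport from interacting particles]{Diffusive transport from interacting particles: hydrodynamic limit and large deviations for the DLSS equation}
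\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Derrida--Lebowitz--Speer--Spohn (DLSS) equation is derived as the hydrodynamic limit of locally interacting diffusions on the circle, in which neighboring particles move in pairs about their center of mass. The convergence is global in time and covers all initial densities of finite entropy, including those with vacuum. We also prove a full large deviation principle. Its rate function is the energy--dissipation functional of the entropy in the diffusive transport distance, and that distance is recovered from the cost of fluctuations over short times. The particle system is of non-gradient type, and its mobility is both unbounded and degenerate. The proof uses no spectral gap estimate.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Motivation and outline}
The DLSS equation
\begin{equation}\label{eq:DLSS}
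 \partial_t\rho=-\pxx\big(\rho\,\pxx\log\rho\big)
\end{equation}
was obtained by formal approximations, first for interface fluctuations in the Toom model \cite{DLSS} and later in quantum kinetic theory \cite{DMR}. It has two gradient flow structures. It is the Wasserstein gradient flow of the Fisher information \cite{GST}. It is also, formally, the gradient flow of the entropy $\ent(\rho)=\int\rho\log\rho$ in the \emph{diffusive transport distance} of Matthes, Rott, Savar\'e and Schlichting \cite{MRSS,MRS}. On the circle $\T=\R/\Z$, a curve $(\mu_t)_{t\in[0,T]}$ of probability measures has the action
\begin{equation}\label{eq:action}
 \act(\mu)=\inf\Big\{\int_0^T\!\!\int_\T w_t^2\dd\mu_t\dd t\ \Big|\ \partial_t\mu=\pxx(w\mu)\Big\},
\end{equation}
and $\dst(\mu_0,\mu_1)^2$ is the least action of a curve that joins $\mu_0$ to $\mu_1$ in unit time.

For the heat equation, a particle system explains both the equation and its geometry. The empirical measure of independent Brownian motions converges to the heat flow, and its large deviations are expressed by the entropy and the Wasserstein distance \cite{DG,ADPZ,MPR}. In \cite{MRS}, Matthes, Rott and Schlichting develop $\dst$ as the second order analogue of the Wasserstein distance. This raises the question whether \eqref{eq:DLSS} and $\dst$ also come from a stochastic particle system.

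We show that they do. For a class of particle systems with finite range interaction, we prove that the empirical measure converges to the solution of the DLSS equation, and that the large deviations are governed by $\ent$ and $\dst$.

\subsection{The particle system}
Let $\Omega_N$ be the set of strictly increasing sequences $(x_k)_{k\in\Z}$ with $x_{k+N}=x_k+1$, modulo the addition of a common integer. Such a sequence describes $N$ ordered particles on $\T$. The empirical measure, the rescaled gaps and the center of mass are
\[
 \mu^N=\frac1N\sum_{k=1}^N\delta_{x_k},\qquad g_k=N(x_{k+1}-x_k),\qquad \bar x=\frac1N\sum_{k=1}^Nx_k\in\T .
\]
The elementary move pushes two neighbors apart and keeps their center of mass fixed. It is generated by $D_k=\frac1N(\partial_{x_{k+1}}-\partial_{x_k})$. In the coordinates $(g,\bar x)$, and with $\partial_j=\partial/\partial g_j$,
\[
 D_k=2\partial_k-\partial_{k-1}-\partial_{k+1}.
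\]
Throughout the paper we fix a number $a>16$. The equilibrium is the probability measure
\[
 \nu_N=Z_N^{-1}\prod_{k=1}^Ng_k^{a-1}\dd x ,
\]
a gas with logarithmic repulsion between neighbors. We also fix a \emph{mobility} $m$. This is a smooth function of finitely many gaps such that
\begin{equation}\label{eq:mob}
 m(sg)=s^{-2}m(g)\quad\text{for all }s>0,\qquad C^{-1}\le g_0^2\,m(g)\le C .
\end{equation}
With the shifts $(\tau_kg)_j=g_{j+k}$, put $m_k=m\circ\tau_k$. The generator and its carr\'e du champ are
\begin{equation}\label{eq:gen}
 L_N\Phi=-N^4\sum_{k=1}^ND_k^*(m_kD_k\Phi),\qquad \Gamma_N(\Phi)=N^4\sum_{k=1}^Nm_k(D_k\Phi)^2,
\end{equation}
where the adjoint of $D_k$ with respect to $\nu_N$ is
\begin{equation}\label{eq:adj}
 D_k^*=A_{k-1}-2A_k+A_{k+1},\qquad A_j=\partial_j+\frac{a-1}{g_j}.
\end{equation}
For $\nu_N$-almost every initial configuration the particles never collide, see Section \ref{sct:paths}.

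The basic example is $m=g_0^{-2}$. In terms of the distances $l_k=x_{k+1}-x_k$ and independent Brownian motions $B_1,\dots,B_N$, it reads
\begin{equation}\label{eq:SDE}
 \dn x_k=\dn\phi_{k-1}-\dn\phi_k,\qquad
 \dn\phi_k=\frac1{l_k^2}\Big(\frac{2a-6}{l_k}-\frac{a-1}{l_{k-1}}-\frac{a-1}{l_{k+1}}\Big)\dn t+\frac{\sqrt2}{l_k}\dd B_k .
\end{equation}
The coefficients do not depend on $N$, and there is no mean field or regularization parameter.

This example has a geometric meaning. A flux $W$ with the constant value $W_k$ on $(x_k,x_{k+1})$ moves the particles, through $\partial_t\mu^N=\pxx W$, with velocity $N^2\sum_kW_kD_k$. If the density on that interval is taken to be $1/g_k$, then $\int W^2/\rho=\frac1N\sum_kg_k^2W_k^2$. So \eqref{eq:SDE} is the Langevin dynamics for $\nu_N$ in a particle version of the diffusive transport metric.

\subsection{Hydrodynamic limit}
Write primes for $x$-derivatives. The entropy dissipation of $\mu\in\Prob(\T)$ is
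\[
 \dis(\mu)=\int_{\{\rho>0\}}\rho\,\big((\log\rho)''\big)^2\dd x
\]
if $\mu$ has a continuous density $\rho\in H^2_{\rm loc}(\{\rho>0\})$, and $\dis(\mu)=\infty$ otherwise. If it is finite, we set $Q(\rho)=\rho(\log\rho)''$ on $\{\rho>0\}$ and $Q(\rho)=0$ elsewhere. A \emph{weak solution} of an equation that involves $Q$ is a distributional solution $\rho\in C([0,T];\Prob(\T))$ with $\int_0^T\dis(\rho_t)\dd t<\infty$. The space $\Prob(\T)$ carries the weak topology.

For $r>0$, let $\pi_r$ be the law of independent Gamma variables $(g_j)_{j\in\Z}$ with shape $a$ and mean $1/r$. A \emph{test function with window $W$}, where $W\subset\Z$ is a finite interval, is an element of $C_c^\infty((0,\infty)^W)$. Let $\test$ be the linear span of all test functions, and define
\begin{equation}\label{eq:kappa}
 \kappa=\inf_{F\in\test}\pi_1\big[m\,(g_0+\dn F)^2\big],\qquad \dn F=\sum_{i\in\Z}D_0(F\circ\tau_i).
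\end{equation}
This Green--Kubo constant is positive and finite. For \eqref{eq:SDE} it satisfies $\frac a{a+1}\le\kappa<1$, see Lemma \ref{lem:kappa}.

\begin{theorem}[Hydrodynamic limit]\label{thm:hydro}
Start the process from laws $f_N\nu_N$ with $\int f_N\log f_N\dd\nu_N\le CN$. Assume that $\mu_0^N$ converges in probability to a probability density $\rho_0$. Then, for every $T>0$, the curve $(\mu^N_t)$ converges in probability in $C([0,T];\Prob(\T))$ to the unique weak solution of
\begin{equation}\label{eq:limit}
 \partial_t\rho=-a\kappa\,\pxx\big(\rho\,\pxx\log\rho\big)
\end{equation}
with initial datum $\rho_0$. Such initial laws exist for every $\rho_0$ with $\ent(\rho_0)<\infty$.
\end{theorem}

Thus all mobilities \eqref{eq:mob} lead to the DLSS equation, and the microscopic details only set the unit of time. No lower bound on the density is assumed. This matters even for smooth positive data, because it is not known whether such solutions stay positive \cite{BLS,MSS26}.

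We are not aware of an earlier rigorous derivation of \eqref{eq:DLSS} as the hydrodynamic limit of a stochastic system. The closest result is due to Mielke, Schlichting and Stephan \cite{MiSS}. They obtain the equation and its diffusive gradient structure from deterministic reaction rate equations on a lattice, which correspond to infinitely many particles per site. Convergent deterministic discretizations are given in \cite{MO,MRSS}. In physics, nonlinear fourth order hydrodynamics and a fluctuation theory have been proposed for lattice gases that conserve the center of mass \cite{HLR,Meerson}. Rigorous fourth order limits are known for Ginzburg--Landau lattice fields \cite{BLO,Nishikawa,Savu1}. Among these, Savu's non-gradient model \cite{Savu1} is the nearest in structure, since it uses the same vector fields $D_k$.

\subsection{Large deviations and diffusive transport}
Let $\PP_N$ be the law of the stationary process on $[0,T]$.

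\begin{theorem}[Large deviations]\label{thm:ldp}
Under $\PP_N$, the curves $(\mu_t^N)$ satisfy the large deviation principle in $C([0,T];\Prob(\T))$, with speed $N$ and with the good rate function
\begin{equation}\label{eq:rate}
 \rate(\mu)=\frac a2\ent(\mu_0)+\frac a2\ent(\mu_T)+\frac1{4\kappa}\act(\mu)+\frac{a^2\kappa}4\int_0^T\dis(\mu_t)\dd t .
\end{equation}
\end{theorem}

After subtraction of the initial cost $a\ent(\mu_0)$, this is a multiple of De Giorgi's energy--dissipation functional for $\ent$ in the metric $\dst$. By the contraction principle, the pair $(\mu_0^N,\mu_T^N)$ has the rate function $\rate_T$ obtained by minimizing $\rate$ over curves with given end points. This function determines the distance.

\begin{corollary}[Short time asymptotics]\label{cor:short}
If $\dis(\rho_0)$ and $\dis(\rho_1)$ are finite, then
\[
 \lim_{T\downarrow0}4\kappa T\,\rate_T(\rho_0,\rho_1)=\dst(\rho_0,\rho_1)^2 .
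\]
\end{corollary}

The proofs follow the general plan of the entropy method \cite{GPV,KOV} in its non-gradient form \cite{Varadhan,Quastel}. Two steps need new arguments.

The first is local equilibrium on macroscopic scales. The Dirichlet form controls only second differences, and its weight $g_k^{-2}$ degenerates at large gaps. We condition on a noisy observation of the gaps. This produces a random chemical potential $\Lambda_k$ whose second differences are controlled and whose size is of order $1/g_k$. The two weights cancel in one summation by parts (Lemma \ref{lem:Lambda}).

The second is the classification of closed forms for the fields $D_k$. For Gaussian measures this was done by Fourier analysis in \cite{Savu2}. We need it for Gamma measures and a singular weight. In place of a spectral gap, we use an explicit cutoff built from the self-decomposability of the Gamma law (Proposition \ref{prp:closed}).

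\subsection{Outlook}
We mention two questions that are left open.
\begin{enumerate}
\item \emph{Weaker repulsion:} The condition $a>16$ is used only in the tail bound \eqref{eq:tail}. Everywhere else $a>4$ suffices. We expect the results to hold also for the ideal gas, $a=1$, with reflection at collisions.
\item \emph{Other mobilities and dimensions:} If $m$ is homogeneous of degree $-1-\alpha$, the formal limit is the equation $\partial_t\rho=-c\,\pxx(\rho^\alpha\pxx\log\rho)$ of \cite{MiSS}. Our proof uses $\alpha=1$, and it relies on the ordering of the particles in one dimension.
\end{enumerate}

\subsection{Plan of the paper}
Section \ref{sct:pde} collects what is needed about the limit equation and the rate function. Closed forms are classified in Section \ref{sct:closed}. In Section \ref{sct:local} we prove local equilibrium and construct corrected test functions. The main results are proved in Section \ref{sct:limit}.

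\section{The limit equation and the rate function}\label{sct:pde}
We identify measures with their densities, and write $\mu^\eps=K_\eps*\mu$ for convolution with the heat kernel on $\T$ at time $\eps$. Quotients by powers of $\rho$ are set to zero on $\{\rho=0\}$. The material of this section is close to known results \cite{Fischer,MSS26,MiSS}. We give proofs for the precise class of curves that arises from the particle system.

\subsection{The dissipation functional}
Let $\mathcal B$ be the set of $\varphi\in C^\infty(\T)$ with $\|\varphi\|_{C^3}\le1$, and put
\[
 B(\rho,\varphi)=-a\kappa\int Q(\rho)\varphi''\dd x .
\]

\begin{lemma}\label{lem:D}
Let $\dis(\rho)<\infty$ and $u=\sqrt\rho$.
\begin{enumerate}[(i)]
\item We have $u\in H^2(\T)$, $Q(\rho)=2(uu''-u'^2)$, and $\int\big(u''^2+\rho''^2/\rho+\rho'^4/\rho^3\big)\le C\dis(\rho)$.
\item The sublevel sets of $\dis$ are compact in $C(\T)$, and on them $Q$ is weakly continuous into $L^2$.
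\item We have $\dis(\rho^\eps)\le C\dis(\rho)$, and $Q(\rho^\eps)/\sqrt{\rho^\eps}\to Q(\rho)/\sqrt\rho$ in $L^2$ as $\eps\to0$.
\item There is a function $e$, independent of $\rho$ and with $e(0+)=0$, such that
\[
 |B(\rho^\eps,\varphi)-B(\rho,\varphi)|\le e(\eps)\,(1+\dis(\rho))\qquad\text{for all }\varphi\in\mathcal B .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) On $\{u>0\}$ let $z=u'^2/u$ and $w=u''-z$, so that $\dis(\rho)=4\int w^2$. Then
\[
 (u'^3/u)'=3zw+2z^2\ge z^2-\tfrac94w^2 .
\]
If $u>0$ everywhere, integrate over $\T$. Otherwise let $(\alpha,\beta)$ be a component of $\{u>0\}$. Integrate from points $\alpha_n\downarrow\alpha$ with $u'(\alpha_n)\ge0$ to points $\beta_n\uparrow\beta$ with $u'(\beta_n)\le0$. In both cases $\int z^2\le\frac94\int w^2$ on the component, so $u''$ is square integrable there. The limits of $u'$ at $\alpha$ and $\beta$ vanish, since $z\in L^2$. Summing over the components gives $u\in H^2(\T)$. Finally, $\rho''/\sqrt\rho=2u''+2z$ and $\rho'^4/\rho^3=16z^2$.

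(ii) On a sublevel set, the functions $u$ are bounded in $H^2$. Along a subsequence they converge weakly in $H^2$ and strongly in $C^1$. Then $Q$ converges weakly, and $\int Q^2/\rho$ is lower semi-continuous.

(iii) Since $Q=\rho''-\rho'^2/\rho$, Jensen's inequality gives
\[
 Q(\rho^\eps)^2/\rho^\eps\le2K_\eps*\big(\rho''^2/\rho+\rho'^4/\rho^3\big).
\]
The right-hand side converges in $L^1$ and almost everywhere, with limit zero on $\{\rho=0\}$. On $\{\rho>0\}$, the functions $Q(\rho^\eps)/\sqrt{\rho^\eps}$ converge almost everywhere. Vitali's theorem gives the claim.

(iv) Both terms are bounded by $C\dis(\rho)^{1/2}$. On each sublevel set of $\dis$ their difference tends to zero uniformly, by (ii), (iii) and the precompactness of $\mathcal B$ in $C^2$.
\end{proof}

\subsection{Uniqueness}
For $H=0$, the next lemma is due to Fischer \cite{Fischer} under the hypothesis $\rho^{1/4}\in L^2(0,T;H^2)$, which we verify in \eqref{eq:quarter}. The last step of the proof uses the square root formulation of \cite{MSS26}.

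\begin{lemma}\label{lem:unique}
Let $H\in L^\infty((0,T)\times\T)$. For each initial probability density, there is at most one weak solution of $\partial_t\rho=(\rho H-a\kappa Q(\rho))''$.
\end{lemma}
\begin{proof}
We rescale time so that $a\kappa=1$. Put $W=\rho H-Q(\rho)$ and $y=\log\rho$, and let $u,z,w$ be as above. Integrals that involve $y$ are taken over $\{\rho>0\}$. We use the following rule:
\begin{equation}\label{eq:ibp}
 \text{if $b\in W^{1,1}_{\rm loc}(\{\rho>0\})$ and $b',\,by'\in L^1$, then }\int_{\{\rho>0\}}b'=0 .
\end{equation}
To see it, multiply $b$ by $\vartheta(\rho/\delta)$, where $\vartheta$ vanishes near $0$ and equals one on $[1,\infty)$, and let $\delta\to0$.

\emph{Step 1: renormalization.} Let $\eta\in C^3([0,\infty))$ with $|\eta'(r)|+r|\eta''(r)|+r^2|\eta'''(r)|\le C$, and let $\varphi$ be smooth. Then
\begin{equation}\label{eq:renorm}
 \frac{\dn}{\dn t}\int\varphi\,\eta(\rho)=\int W\big(\varphi\,\eta'(\rho)\big)'',
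\end{equation}
in integrated form from $0$ to almost every $t$. Indeed, this holds for $(\rho^\eps,W^\eps)$. The right-hand sides converge for almost every $t$, since $\rho_t\in H^2$. They are bounded by $C(1+\dis(\rho_t))$, by Lemma \ref{lem:D} and Jensen's inequality.

\emph{Step 2: an additional estimate.} For $\gamma,\delta>0$, take $\varphi=1$ and
\[
 \eta''(r)=-(r+\gamma)^{-1/2}(r+\delta)^{-1},\qquad \eta(0)=\eta'(\infty)=0 .
\]
Then $0\le\eta(r)\le4\sqrt r$. Only $\eta''$ and $\eta'''$ enter the right-hand side of \eqref{eq:renorm}, so we can let $\delta\to0$ by dominated convergence. With the concave function $A(\rho)=\rho/\sqrt{\rho+\gamma}$, we obtain
\[
 \iint(y''-H)\big(Ay''+(\rho A_\rho-A)y'^2\big)\le4 .
\]
By \eqref{eq:ibp}, $\int(\rho A_\rho-A)y'^2y''=\frac13\int\rho^2|A_{\rho\rho}|y'^4$. Since $|\rho A_\rho-A|\le A\le u$, the terms with $H$ are bounded by $C\iint u(|y''|+y'^2)$, which is finite by Lemma \ref{lem:D}. Fatou's lemma for $\gamma\to0$ yields
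\begin{equation}\label{eq:quarter}
 \iint u\,(y''^2+y'^4)<\infty .
\end{equation}

\emph{Step 3: the equation for $u$.} Take $\eta(r)=\sqrt{r+\delta}$ in \eqref{eq:renorm}. By \eqref{eq:quarter} and dominated convergence, $\frac{\dn}{\dn t}\int\varphi u=\frac12\int_{\{u>0\}}W(\varphi/u)''$. Now $Q=2uw$, and
\[
 uw\,(\varphi/u)''=u''\varphi''-\varphi u''^2/u+\big(\varphi zu'/u-z\varphi'\big)' .
\]
The last term integrates to zero by \eqref{eq:ibp} and \eqref{eq:quarter}. Therefore
\begin{equation}\label{eq:root}
 \frac{\dn}{\dn t}\int\varphi u=\int\Big(\varphi\frac{u''^2}u-u''\varphi''\Big)+\frac12\int H\big(u\varphi''-2u'\varphi'-\varphi u''+2\varphi z\big).
\end{equation}

\emph{Step 4: comparison.} Let $v^2$ be a second solution with the same datum. On $\{uv>0\}$ define
\[
 S(u,v)=uv\big((\log(u/v))'\big)^2,\qquad R(u,v)=uv\,(u''/u-v''/v)^2,
\]
and let both vanish elsewhere. Use \eqref{eq:root} for $u$ with $\varphi=v^{2\eps}$, and for $v$ with $\varphi=u^{2\eps}$. Jensen's inequality $(u''^2/u)^\eps\ge((u^\eps)'')^2/u^\eps$ gives
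\[
 \frac{\dn}{\dn t}\int u^\eps v^\eps\ge\int R(u^\eps,v^\eps)+\int H\,S(u,v)+o(1),
\]
where the error tends to zero in $L^1(0,T)$. For smooth positive functions $p,q$, the inequality $pq\log^2(p/q)\le(p-q)^2$ shows that
\[
 \int S(p,q)=-\int(p''q-pq'')\log(p/q)\le\Big(\int R(p,q)\Big)^{1/2}\|p-q\|_2 .
\]
Hence $\int R(u^\eps,v^\eps)\ge\|H\|_\infty\int S(u^\eps,v^\eps)-C\|u-v\|_2^2$. Let $\eps\to0$ and apply Fatou's lemma to $S$. Since $\|u-v\|_2^2=2-2\int uv$, we get $\|u_t-v_t\|_2^2\le C\int_0^t\|u_s-v_s\|_2^2\dd s$ for almost every $t$. Thus $u=v$.
\end{proof}

\subsection{The rate function}
For a curve with $\int_0^T\dis(\mu_t)\dd t<\infty$ and for $\varphi\in C^\infty([0,T]\times\T)$, put
\begin{equation}\label{eq:ell}
 \ell(\mu,\varphi)=\langle\varphi_T,\mu_T\rangle-\langle\varphi_0,\mu_0\rangle-\int_0^T\big(\langle\partial_t\varphi_t,\mu_t\rangle+B(\mu_t,\varphi_t)\big)\dd t .
\end{equation}

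\begin{lemma}\label{lem:rate}
The sublevel sets of $\rate$ are compact. If $\ent(\mu_0)$ and $\int_0^T\dis(\mu_t)\dd t$ are finite, then
\begin{equation}\label{eq:dual}
 \rate(\mu)=a\ent(\mu_0)+\sup_\varphi\Big[\ell(\mu,\varphi)-\kappa\int_0^T\langle\varphi_t''^2,\mu_t\rangle\dd t\Big].
\end{equation}
Every $\mu$ with $\rate(\mu)<\infty$ is a limit of smooth positive curves $\mu^n$ with $\rate(\mu^n)\to\rate(\mu)$.
\end{lemma}
\begin{proof}
All terms in \eqref{eq:rate} are non-negative and lower semi-continuous. For $\act$ this holds because, by the Riesz representation theorem, it is a supremum of continuous affine functionals. Compactness follows from
\[
 |\langle\varphi,\mu_t-\mu_s\rangle|\le\|\varphi''\|_\infty\big(\act(\mu)|t-s|\big)^{1/2}.
\]

Again by the Riesz theorem, the supremum in \eqref{eq:dual} is finite if and only if $\partial_t\rho=W''$ for some $W\in\sqrt\rho\,L^2((0,T)\times\T)$, that is, if and only if $\act(\mu)<\infty$. It then equals the minimum of $\frac1{4\kappa}\iint(W+a\kappa Q)^2/\rho$ over these $W$. As in Lemma \ref{lem:D}(iii), $W^\eps/\sqrt{\rho^\eps}\to W/\sqrt\rho$ in $L^2$. So the identity
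\[
 \ent(\rho_T^\eps)-\ent(\rho_0^\eps)=\iint W^\eps Q(\rho^\eps)/\rho^\eps
\]
passes to the limit $\eps\to0$. Expanding the square gives \eqref{eq:dual}.

Convolution with $K_\eps$ does not increase $\ent$ or $\act$, and $\int\dis(\rho_t^\eps)\dd t\to\int\dis(\rho_t)\dd t$ by Lemma \ref{lem:D}(iii). Hence $\rate(\rho^\eps)\to\rate(\rho)$. The curve $\rho^\eps$ is bounded below, and it lies in $H^1(0,T;H^j(\T))$ for every $j$. Extend it constantly outside $[0,T]$ and mollify in time.
\end{proof}

\section{Closed forms}\label{sct:closed}
\subsection{Statement and consequences}
Let $\mathsf H_r=L^2(m\,\pi_r)$, with scalar product $\langle\cdot,\cdot\rangle_r$ and norm $\|\cdot\|_r$. Since $1/m$ is integrable, $\mathsf H_r\subset L^1(\pi_r)$. In this section a subscript on a function of $g\in(0,\infty)^\Z$ denotes a shift, as in $\omega_k=\omega\circ\tau_k$. Formula \eqref{eq:adj} also gives the adjoint of $D_k$ with respect to each $\pi_r$.

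\begin{definition}
A function $\omega\in\mathsf H_r$ is \emph{closed} if $\pi_r[\omega_iD_j^*F]=\pi_r[\omega_jD_i^*F]$ for all $i,j\in\Z$ and all test functions $F$ whose window contains $i\pm1$ and $j\pm1$.
\end{definition}

The function $g_0$ is closed, because $D_jg_i$ is symmetric in $i$ and $j$.

\begin{proposition}\label{prp:closed}
If $\omega\in\mathsf H_r$ is closed, then $\omega-r\pi_r[\omega]\,g_0$ belongs to the closure of $\dn\test$ in $\mathsf H_r$.
\end{proposition}

We first record what this gives. For $F\in\test$ and $r,s>0$, put
\[
 F^{(s)}(g)=s^{-2}F(sg),\qquad \kappa_F(r)=\|g_0+\dn F\|_r^2 .
\]
The homogeneity of $m$ implies
\begin{equation}\label{eq:scale}
 \|g_0+\dn F^{(s)}\|_r^2=\kappa_F(r/s).
\end{equation}
In particular, the infimum \eqref{eq:kappa} has the same value for every density $r$. This is why the macroscopic mobility is exactly linear in $\rho$.

\begin{lemma}\label{lem:kappa}
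\begin{enumerate}[(i)]
\item If $\omega\in\mathsf H_r$ is closed and $\alpha=r\pi_r[\omega]$, then $\|\omega\|_r^2\ge\kappa\alpha^2$, and
\[
 \big|\langle\omega,g_0+\dn F^{(s)}\rangle_r-\kappa\alpha\big|\le\|\omega\|_r\,\big(\kappa_F(r/s)-\kappa\big)^{1/2}.
\]
\item Each $\kappa_F$ is bounded and continuous on $(0,\infty)$.
\item We have $1/\pi_1[1/m]\le\kappa\le\pi_1[mg_0^2]$. For $m=g_0^{-2}$, we have $\frac a{a+1}\le\kappa<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\xi$ be the projection of $g_0$ onto $(\dn\test)^\perp$ in $\mathsf H_r$. Then $\|\xi\|_r^2=\kappa$, and $\|g_0+\dn F^{(s)}-\xi\|_r^2=\kappa_F(r/s)-\kappa$. By Proposition \ref{prp:closed}, $\langle\omega,\xi\rangle_r=\kappa\alpha$. Both claims follow from the Cauchy--Schwarz inequality.

(ii) The function $\dn F$ is bounded, and it vanishes unless one of $g_{-1},g_0,g_1$ exceeds some $c>0$. Now use $\pi_r[g_0^{-2}]=Cr^2$ and $\pi_r(g_1>c)\le Cr^{-2}$. Continuity follows by dominated convergence.

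(iii) Since $\sum_kD_kF=0$, we have $\pi_1[g_0+\dn F]=1$. The lower bound follows from the Cauchy--Schwarz inequality, and the upper bound from the choice $F=0$. For $m=g_0^{-2}$, take $F=\psi(g_0)\psi(g_1)$ with $\pi_1[\psi(g_0)]=0\ne\pi_1[\psi(g_0)/g_0]$. Because
\[
 D_k^*g_k^{-1}=(4-2a)g_k^{-2}+(a-1)g_k^{-1}(g_{k-1}^{-1}+g_{k+1}^{-1}),
\]
we find $\langle g_0,\dn F\rangle_1=2(a-1)\pi_1[\psi(g_0)/g_0]^2\ne0$. So $F=0$ is not optimal.
\end{proof}

The proof of Proposition \ref{prp:closed} takes a potential of $\omega$ in a large box and switches off its dependence on the sites near the boundary. The operators $D_k$ are second differences, so the cutoff has to multiply the derivatives $\partial_j$ by a factor that is smooth in $j$. The next two subsections provide two operations with this property. We write $\pi=\pi_1$.

\subsection{Partial resampling}
The Gamma law is self-decomposable, see e.g.\ \cite{GL}. We need this fact together with a weighted estimate.

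\begin{lemma}\label{lem:noise}
Let $g\sim\pi$ and $\chi_j\in[0,1]$. There are independent variables $\eta_j\ge0$, independent of $g$, such that the sequence $\tilde g_j=\chi_jg_j+\eta_j$ has law $\pi$. If $Y$ is a function of $\tilde g$ and of variables independent of $(g,\eta)$, then
\begin{equation}\label{eq:weighted}
 \big\|g_k^{-1}\E[\tilde g_kY\,|\,g]\big\|_2\le C\|Y\|_2,
\end{equation}
where $C$ depends only on $a$.
\end{lemma}
\begin{proof}
We first work at one site and show that $\E[g^{-2}|\tilde g]\le C(1+\tilde g^{-2})$. The cases $\chi\in\{0,1\}$ are clear. Otherwise start from $\tilde g$. Given $\tilde g$, let $n$ be Poisson with mean $a\tilde g(1-\chi)/\chi$. Given both, let $b$ have the law Beta$(a,n)$, with $b=1$ if $n=0$. Conditionally on $n$, the variable $\tilde g$ is Gamma with shape $a+n$ and rate $a/\chi$. Hence $g=b\tilde g/\chi$ is Gamma with shape and rate $a$, and it is independent of $\eta=(1-b)\tilde g$. The bound follows from $\E[b^{-2}|n]\le(1+n)^2$.

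Next, $\E[1+\tilde g_k^2|g]\le C(1+g_k^2)$. By the conditional Cauchy--Schwarz inequality, the square of the left-hand side of \eqref{eq:weighted} is at most
\[
 C\,\E\Big[(1+g_k^{-2})\frac{\tilde g_k^2}{1+\tilde g_k^2}Y^2\Big]\le C\,\E[Y^2].\qedhere
\]
\end{proof}

\subsection{Resetting the conserved quantities}
Let $L$ be large, $n=2L+1$, and $t_j=j/L$ for $|j|\le L$. The fields $D_k$ with $|k|<L$ form a basis of the tangent space to the convex \emph{slices} of $(0,\infty)^n$ on which $\sum g_j$ and $\sum t_jg_j$ are constant. A \emph{tilt} of $\tilde g\in(0,\infty)^n$ is a vector $(e^{\theta_j}\tilde g_j)$ with $\theta_j=\alpha+\beta t_j$. For $p\in\R^2$ with $|p|\le\sqrt n$, the function
\[
 V(\alpha,\beta)=\sum_j\tilde g_je^{\theta_j}-(n+p_1)\alpha-p_2\beta
\]
is strictly convex and coercive. Its minimizer defines the unique tilt $\hat g=\Pi_p\tilde g$ with
\[
 \sum_j\hat g_j=n+p_1,\qquad\sum_jt_j\hat g_j=p_2 ,
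\]
and $\hat g$ depends smoothly on $(\tilde g,p)$. Let $\mathcal G$ be the set of those $\tilde g$ for which $n/100\le\sum_{t_j\in J}\tilde g_j\le n$ holds for each of the four intervals
\[
 J_1=[-\tfrac13,-\tfrac16),\quad J_2=[-\tfrac16,\tfrac16],\quad J_3=(\tfrac16,\tfrac14],\quad J_4=[\tfrac34,1].
\]
By the law of large numbers, $\pi(\mathcal G)\to1$ as $L\to\infty$.

\begin{lemma}\label{lem:tilt}
For $\tilde g\in\mathcal G$ the following hold, with constants independent of $L$.
\begin{enumerate}[(i)]
\item $(1+\beta^2)e^{\alpha+\beta t}\le C$ for $t\in[\frac13,\frac23]$.
\item The eigenvalues of the matrix $\sum_j\hat g_j(1,t_j)^{\otimes2}$ lie in $[cn,Cn]$.
\item If $\sum_j\tilde g_j\le Kn$, then $|\alpha|+|\beta|\le C_K$.
\end{enumerate}
Now let $\tilde g\sim\pi$, and let $p$ be independent of $\tilde g$ and uniform on $\{|p|\le\sqrt n\}$. Then $(\alpha,\beta)\to0$ in probability, and for all measurable $Z\ge0$,
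\begin{equation}\label{eq:density}
 \E\big[\one_{\mathcal G}(\tilde g)Z(\hat g)\big]\le C\pi[Z].
\end{equation}
\end{lemma}
\begin{proof}
(i) Since $\sum\hat g_j\le2n$, we have $\theta_j\le C$ at some point of $J_3$ and at some point of $J_4$. Hence $\alpha+\beta t\le C-|\beta|/12$ on $[\frac13,\frac23]$.

(ii) As $\theta_j$ is monotone in $j$, the mass of $\hat g$ in $J_2$ is at most $100$ times its mass in $J_1\cup J_3$. Therefore $\sum t_j^2\hat g_j\ge cn$. The off-diagonal entry is $p_2=O(\sqrt n)$.

(iii) Compare $V(0,0)\le Kn$ with $V(\alpha,\beta)\ge\frac n{100}e^{\alpha+|\beta|/6}-(n+p_1)\alpha-\sqrt n|\beta|$.

Under $\pi$ we have $\nabla V(0,0)=O(\sqrt n)$ in probability, while on $\mathcal G$ the Hessian of $V$ is at least $cn$ in the unit disc. So the minimizer tends to zero in probability.

For \eqref{eq:density}, condition on $g^0=\Pi_0\tilde g$, and parametrize the tilts of $g^0$ by $z\in\R^2$. Tilts are translations in the variables $\log g_j$, and $\sum t_j=0$. Hence the conditional law of $\pi$ has the density $e^{-aU}/\int e^{-aU}$ in $z$, where
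\[
 U(z)=\sum_jg_j^0e^{z_1+z_2t_j}-nz_1-n,\qquad U(0)=0,\quad\nabla U(0)=0 .
\]
The point $\hat g$ corresponds to $z=(\nabla U)^{-1}(p)$. Its conditional density is at most $n^{-1}\det\nabla^2U$ on $\{|\nabla U|\le\sqrt n\}$, and zero elsewhere. If some tilt of $g^0$ lies in $\mathcal G$, then (ii) gives $cn\le\nabla^2U\le Cn$ for $|z|\le1$. By convexity, $\int e^{-aU}\le C/n$, and $|\nabla U(z)|\le\sqrt n$ forces $|z|\le C/\sqrt n$ and $U(z)\le C$. So the ratio of the two densities is bounded.
\end{proof}

\subsection{Proof of Proposition \ref{prp:closed}}
By scaling we assume $r=1$, and by subtracting a multiple of $g_0$ we assume $\pi[\omega]=0$. The norm of $\mathsf H_1$ is equivalent to $\|\omega/g_0\|_2$. So let $J$ be a function with $g_0J\in L^2(\pi)$ that annihilates $\dn\test$. By shift invariance this means
\begin{equation}\label{eq:sol}
 \sum_k\pi[J_kD_kF]=0\qquad\text{for all }F\in\test .
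\end{equation}
We have to show that $\pi[J\omega]=0$. All limits below are for $L\to\infty$.

\emph{Step 1: a potential in the box.} The conditional expectations of $\omega_k$, $|k|<L$, given $(g_j)_{|j|\le L}$, satisfy $D_i\omega_j=D_j\omega_i$ in the sense of distributions. Mollify them by averaging over small translations with positive entries. Such translations are bounded and strongly continuous on $L^2(g_k^{-2}\pi)$. Using also martingale convergence, we obtain smooth functions $\omega_k^L$ on $(0,\infty)^n$ with
\begin{equation}\label{eq:approx}
 D_i\omega_j^L=D_j\omega_i^L,\qquad\frac1n\sum_{|k|<L}\big\|(\omega_k^L-\omega_k)/g_k\big\|_2^2\to0 .
\end{equation}
The slices are convex, so there is a smooth function $\Psi$ on $(0,\infty)^n$ with $D_k\Psi=\omega_k^L$ for $|k|<L$. We normalize it to vanish on the tilts of $(1,\dots,1)$, which meet each slice exactly once. Put
\[
 \Xi=\frac1n\max_{|k|<L}\Big|\sum_{-L<i\le k}\omega_i^L\Big| .
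\]
The ergodic theorem and \eqref{eq:approx} give $\pi[\Xi]\to0$. On the set $\{\sum g_j^2\le Kn\}$ we have $\Xi^2\le\frac Kn\sum(\omega_k^L/g_k)^2$, and the right-hand side is uniformly integrable. Thus, for every $K$,
\begin{equation}\label{eq:Xi}
 \pi[\Xi]\to0,\qquad\pi\big[\Xi^2\,\one\{\textstyle\sum g_j^2\le Kn\}\big]\to0 .
\end{equation}

\emph{Step 2: the cutoff.} Fix a small $\gamma>0$. Choose $\chi\in C_c^\infty((\frac13,\frac23))$ with values in $[0,1]$, equal to one on an interval of length $\frac14$, and zero at distance more than $\gamma$ from that interval. Let $\tilde g$ be as in Lemma \ref{lem:noise} with $\chi_j=\chi(t_j)$. Let $p$ be as in Lemma \ref{lem:tilt}, independent of $(g,\eta)$, and let $\hat g=\Pi_p\tilde g$.

Choose a compact set $\mathcal N$ of values of $(\eta_j)_{|j|\le L}$, with probability tending to one, on which
\[
 \sum_j\eta_j^2\le Cn,\qquad \eta_j>0\text{ whenever }\chi_j=0,\qquad\tilde g\in\mathcal G .
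\]
The last condition involves only $\eta$, since $\chi$ vanishes on $J_1,\dots,J_4$. Define the smooth function
\[
 G(g)=\E\big[\one_{\mathcal N}\Psi(\hat g)\,\big|\,g\big].
\]
To differentiate it, let $\zeta\in\R^n$ be the solution of
\[
 2\zeta_k-\zeta_{k-1}-\zeta_{k+1}=\omega_k^L(\hat g)\quad(|k|<L),\qquad\sum_j\hat g_j\zeta_j=\sum_jt_j\hat g_j\zeta_j=0 .
\]
The derivative of $\Psi$ at $\hat g$, in a direction $v$ tangent to the slice, is $\zeta\cdot v$. The vector $\partial\hat g/\partial\tilde g_j$ is tangent to the slice. It is the sum of $e^{\theta_j}$ times the $j$th unit vector and of a linear combination of $(\hat g_i)$ and $(t_i\hat g_i)$. Therefore
\begin{equation}\label{eq:dG}
 \partial_jG=\E\big[\one_{\mathcal N}\,\chi_je^{\theta_j}\zeta_j\,\big|\,g\big].
\end{equation}
Sum the equation for $\zeta$ twice, and use Lemma \ref{lem:tilt}(ii) to bound the affine part. On $\mathcal N$ this gives
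\[
 |\zeta_j|\le Cn^2\,\Xi(\hat g),\qquad|\zeta_{j+1}-\zeta_j|\le Cn\,\Xi(\hat g).
\]
By Lemma \ref{lem:tilt}(i), the function $t\mapsto\chi(t)e^{\alpha+\beta t}$ is bounded in $C^2$. With $\bar\Xi=\E[\one_{\mathcal N}\Xi(\hat g)|g]$, formula \eqref{eq:dG} and the discrete product rule now yield
\begin{equation}\label{eq:DG}
 |\partial_jG|\le Cn^2\bar\Xi,\qquad|D_kG-b_k|\le C_\chi\bar\Xi,\qquad b_k:=\chi_k\E\big[\one_{\mathcal N}e^{\theta_k}\omega_k^L(\hat g)\,\big|\,g\big].
\end{equation}
For $|k|\ge L$ we have $D_kG=0$.

\emph{Step 3: truncation.} The distribution function $P$ of the Gamma law satisfies $P(1-P)\le CP'$. Replacing one coordinate at a time, we get $\E|G(g)-G(g')|\le C\sum_j\pi[|\partial_jG|]$ for an independent copy $g'$ of $g$. By \eqref{eq:DG}, \eqref{eq:density} and \eqref{eq:Xi}, this is $o(n^3)$. After subtracting a constant from $G$, we thus have $n^{-3}G\to0$ in probability.

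Let $S$ be smooth and bounded, with $|S'|\le1$ and $S(s)=s$ on $[-1,1]$. Let $h(s)=s^2+s^{-2}$ and $\bar h=\pi[h(g_0)]$. Let $\vartheta\in C_c^\infty(\R;[0,1])$ be equal to one on $[0,2\bar h]$. Then
\[
 F=\Theta\cdot n^3S(n^{-3}G),\qquad\Theta=\vartheta\Big(\frac1n\sum_{|j|\le L}h(g_j)\Big),
\]
is a test function. The factor $\Theta_1=\Theta\,S'(n^{-3}G)$ is bounded by one and tends to one in probability. We claim that
\begin{equation}\label{eq:DF}
 \frac1n\sum_k\big\|(D_kF-\Theta_1b_k)/g_k\big\|_2^2\to0 .
\end{equation}
There are two contributions. The first comes from $D_kG-b_k$. Where $\Theta\ne0$, we have $\sum g_j^{-2}\le Cn$, and on $\mathcal N$ also $\sum\hat g_j^2\le Kn$, by Lemma \ref{lem:tilt}(iii). So this contribution is at most $C_\chi\E[\Theta^2\bar\Xi^2]$, which tends to zero by \eqref{eq:density} and \eqref{eq:Xi}.

The second comes from $D_k\Theta$. We use $h'^2\le Ch^3$, the bound $\sum h(g_j)\le Cn$ on the support of $\Theta$, and the independence of $g_{\pm(L+1)}$ from the box. They bound this contribution by
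\begin{equation}\label{eq:tail}
 C\,n^{-1}\cdot n^6\cdot n^{-2}\cdot n^4\ \pi\Big(\sum_{|j|\le L}h(g_j)\ge2n\bar h\Big).
\end{equation}
For independent identically distributed variables with a finite moment of order $q\ge1$, the probability that the average of $n$ of them deviates from the mean by a fixed amount is $o(n^{1-q})$, see \cite{BK}. Since $a>16$, we have $\pi[h(g_0)^8]<\infty$. Hence \eqref{eq:tail} tends to zero, and \eqref{eq:DF} is proved.

\emph{Step 4: the main term.} Write $e^{\theta_k}\omega_k^L(\hat g)=\tilde g_k\,e^{2\theta_k}\,\omega_k^L(\hat g)/\hat g_k$. By Lemma \ref{lem:tilt}(i), \eqref{eq:weighted} and \eqref{eq:density},
\begin{equation}\label{eq:bk}
 \|b_k/g_k\|_2\le C\|\omega_k^L/g_k\|_2,
\end{equation}
with $C$ independent of $\chi$. Let $\mathcal K$ be the set of those $k$ for which $t_k$ lies in the chosen interval of length $\frac14$, so that $|\mathcal K|/n\to\frac18$. By \eqref{eq:bk} and \eqref{eq:approx}, the indices outside $\mathcal K$ contribute at most $C\gamma+o(1)$ to $\frac1n\sum_k|\pi[J_kb_k]|$.

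For $k\in\mathcal K$ we have $\tilde g_k=g_k$, and we claim that
\begin{equation}\label{eq:main}
 \frac1n\sum_{k\in\mathcal K}\big\|(b_k-\omega_k)/g_k\big\|_2^2\to0 .
\end{equation}
By \eqref{eq:approx}, \eqref{eq:density} and Lemma \ref{lem:tilt}(i), we may replace both $\omega_k^L/g_k$ and $\omega_k/g_k$ by $\psi_k$, where $\psi$ is a test function close to $\omega/g_0$ in $L^2(\pi)$. For all but boundedly many $k\in\mathcal K$, the window of $\psi_k$ lies in $\mathcal K$. For these, $\one_{\mathcal N}e^{2\theta_k}\psi_k(\hat g)-\psi_k(g)$ is bounded and tends to zero in probability, uniformly in $k$, because $(\alpha,\beta)\to0$. This proves \eqref{eq:main}.

Finally, insert $F$ into \eqref{eq:sol} and divide by $n$. By \eqref{eq:DF}, \eqref{eq:main} and the uniform integrability of the $J_k\omega_k$, we obtain $\frac18|\pi[J\omega]|\le C\gamma$. Since $\gamma$ is arbitrary, $\pi[J\omega]=0$. \qed

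\section{Local equilibrium}\label{sct:local}
A \emph{state} is a probability density $f=\psi^2$ with respect to $\nu_N$, where $\psi\in C_c^\infty(\Omega_N)$. In this section $x$ has law $f\nu_N$, and $k$ is an independent index, uniform in $\{1,\dots,N\}$. The symbol $\E$ includes the average over $k$. Put
\[
 \omega_j=N^2D_j\log f,\qquad I_N(f)=\frac4N\int\Gamma_N(\psi)\dd\nu_N=\E[m_k\omega_k^2].
\]
Since $f$ has compact support, we have for all smooth $F$ on $\Omega_N$
\begin{equation}\label{eq:byparts}
 \E[\omega_jF]=N^2\,\E[D_j^*F].
\end{equation}

\subsection{A random chemical potential}
Fix $\sigma\in(0,\frac12)$. Let $b_1,\dots,b_N$ be independent of each other and of $(x,k)$. We take their common density $q$ to be smooth, supported in $[1-\sigma,1+\sigma]$, and such that $(q'/q)(b_1)$ has moments of all orders. Indices are read modulo $N$. Put $\check g_j=b_jg_j$, let $\mathcal F$ be the $\sigma$-field generated by $(\check g,\bar x,k)$, and define
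\[
 \Lambda_j=\E\big[s(b_j)/g_j\,\big|\,\mathcal F\big],\qquad s(b)=a-2-b\,q'(b)/q(b).
\]
Note that $\E[s(b_j)]=a-1$. Representing a logarithmic derivative as a conditional expectation is a classical device from information theory \cite{Blachman}. Let $\Lambda^N$ be the piecewise linear function on $\T$ with $\Lambda^N(j/N)=\Lambda_j$.

\begin{lemma}\label{lem:Lambda}
Let $f$ be a state and $I=I_N(f)$. The following hold for all $j$, with constants that may depend on $\sigma$ but not on $N$ or $f$.
\begin{enumerate}[(i)]
\item $N^2\Delta\Lambda_j=\E[\omega_j|\mathcal F]$, where $\Delta\Lambda_j=\Lambda_{j-1}-2\Lambda_j+\Lambda_{j+1}$.
\item $\E|g_j\Lambda_j|^p\le C_p$ for every $p\in[1,\infty)$.
\item $\E\|\Lambda^N\|_{H^1(\T)}^3+\E[g_j^{-3}]\le C(1+I^{3/4})$.
\item $\E\big|\frac1l\sum_{i=j+1}^{j+l}\big(\Lambda_i-(a-1)/g_i\big)\big|^2\le C(1+I^{1/2})/l$ for $1\le l\le N$.
\end{enumerate}
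\end{lemma}
\begin{proof}
Let $F=F(\check g,\bar x)$ be smooth. Regarded as a function of $g$ and $b$, it satisfies $g_j\partial_jF=b_j\partial_{b_j}F$. Integration by parts in $b_j$ gives
\begin{equation}\label{eq:score}
 \E[A_jF]=\E\big[s(b_j)F/g_j\big]=\E[\Lambda_jF].
\end{equation}
Together with \eqref{eq:byparts} and \eqref{eq:adj}, this proves (i). Assertion (ii) follows from $\check g_j\Lambda_j=\E[b_js(b_j)|\mathcal F]$.

For (iii), we sum by parts and use (i):
\[
 \|(\Lambda^N)'\|_2^2=-\frac1N\sum_j\Lambda_j\,N^2\Delta\Lambda_j=-\frac1N\sum_j(\check g_j\Lambda_j)\,\E[\omega_j/\check g_j|\mathcal F]\le X_1X_2 .
\]
Here $X_1$ and $X_2$ are the quadratic means over $j$ of the two factors. By (ii), all moments of $X_1$ are bounded, and by \eqref{eq:mob}, $\E[X_2^2]\le CI$. So $\E[(X_1X_2)^{3/2}]\le CI^{3/4}$. Since $\sum g_j=N$, we also have
\[
 \min_j|\Lambda_j|\le\frac1N\sum_jg_j|\Lambda_j|\le2X_1 .
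\]
This proves the bound on $\Lambda^N$. The choice $F=\check g_j^{-2}$ in \eqref{eq:score} gives $(a-3)\E[\check g_j^{-2}/g_j]=\E[\Lambda_j\check g_j^{-2}]$. By H\"older's inequality, $\E[g_j^{-3}]\le C\E|\Lambda_j|^3$.

For (iv), put $c_0=(a-1)/\E[1/b_1]$. By independence of the $b_i$ and by (iii), the block averages of
\[
 s(b_i)/g_i,\qquad c_0/\check g_i,\qquad(a-1)/g_i
\]
differ in mean square by at most $C(1+I^{1/2})/l$. The second average is $\mathcal F$-measurable. Hence the same bound holds after the first one is conditioned on $\mathcal F$.
\end{proof}

\subsection{The two-scale limit}
\begin{proposition}\label{prp:twoscale}
Let $f_N$ be states along a sequence $N\to\infty$, with $I_N(f_N)\to I<\infty$. Along a subsequence, the following hold.
\begin{enumerate}[(i)]
\item The triple $(\mu^N,x_k,\tau_kg)$ converges in law to a triple $(\rho,x,g)$. Here $\rho$ is a random continuous density. Given $\rho$, the point $x$ has law $\rho$. Given both, $g$ has law $\pi_{\rho(x)}$.
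\item There is a measurable family $\omega=\omega(\rho,x)\in\mathsf H_{\rho(x)}$ with $\E\|\omega\|_{\rho(x)}^2\le I$, such that
\[
 \E\big[m_k\omega_k\,\xi(\mu^N,x_k,\tau_kg)\big]\to\E\langle\omega,\xi(\rho,x,\cdot)\rangle_{\rho(x)}
\]
for all continuous $\xi$ with $|\xi|\le C(1+g_0)$.
\item Almost surely, $\omega$ is closed, and $\rho(x)\,\pi_{\rho(x)}[\omega]=a(\log\rho)''(x)$. Moreover, $a^2\kappa\,\E[\dis(\rho)]\le I$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: compactness.} Let $X^N$ be the piecewise linear function with $X^N(j/N)=x_j$. The non-decreasing functions with $X(y+1)=X(y)+1$, taken modulo integers, form a compact set in $L^1_{\rm loc}$. By Lemma \ref{lem:Lambda}(iii) and $\E[g_k]=1$, we may assume that
\[
 \big(X^N,\Lambda^N,k/N,\tau_kg,\sqrt{m_k}\,\omega_k\big)\to(X,aR,y,g,w)\qquad\text{in law},
\]
with uniform convergence in the second entry. We take this limit jointly for $\sigma=\frac13,\frac14,\dots$ The label $y$ is uniform on $\T$ and independent of $(X,R)$. Since $X$ has only countably many jumps, $(\mu^N,x_k)$ converges along with these variables to $(\mu,x)$, where $\mu$ is the image of Lebesgue measure under $X$, and $x=X(y)$. By Lemma \ref{lem:Lambda}(iv),
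\begin{equation}\label{eq:lambda}
 \lambda_l:=\frac1l\sum_{j=1}^l\frac{a-1}{g_j}\to\lambda:=aR(y)\qquad\text{in $L^2$ as }l\to\infty .
\end{equation}
In particular, $R$ does not depend on $\sigma$.

\emph{Step 2: the law of the gaps.} Shifting $k$ by one changes $k/N$ by $1/N$. So the sequence $g$ is stationary, conditionally on $(X,R,y)$. Let $F$ be a bounded $C^1$ function of finitely many gaps, with bounded gradient. At finite $N$ we have $\E[g_k^2]\le N$, and therefore $N^{-2}\E|\omega_k|\le CN^{-3/2}$. Hence \eqref{eq:byparts} gives $\E[D_j^*F]=0$ in the limit, for every $j$. This says that $j\mapsto\E[A_jF]$ is affine. It is also bounded, hence constant. Averaging over $j=1,\dots,l$ and using \eqref{eq:lambda}, we find that the constant is $\E[\lambda F]$.

Apply this to $F\cdot\vartheta(\lambda_l\circ\tau_i)$. Here $F$ is a test function, $i$ lies to the right of its window, and $\vartheta\in C_c^1(\R)$. Letting $l\to\infty$, we obtain for all $j$ in the window
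\[
 \E\big[(A_jF-\lambda F)\,\vartheta(\lambda)\big]=0 .
\]
Conditionally on $\lambda$, each finite-dimensional marginal $P$ of $g$ thus solves $\partial_jP=((a-1)/g_j-\lambda)P$ in the sense of distributions. It follows that $\lambda>0$, and that $g$ has the conditional law $\pi_{R(y)}$. This law is extremal among stationary laws, so it is also the conditional law given $(X,R,y)$. In particular, $R>0$ almost everywhere.

\emph{Step 3: the density.} Let $\vartheta\in C_c((0,\infty))$. By Lemma \ref{lem:Lambda}(ii), $\vartheta(\Lambda_k)g_k$ is bounded in every $L^p$. Recall that $g_k$ is the slope of $X^N$. For bounded continuous $G(X,R)$ and $\varphi\in C(\T)$, Step 2 therefore gives
\[
 \E\Big[G\int_\T\varphi\,\vartheta(aR)\dd X\Big]=\E\Big[G\int_\T\varphi\,\vartheta(aR)\frac{\dn y}R\Big].
\]
Thus $X'=1/R$ on the open set $\{R>0\}$, which has full measure. So $X$ is strictly increasing and has a continuous generalized inverse $Y$. The measure $\mu$ has the continuous density $\rho=R\circ Y$, and $\rho(x)=R(y)$. This proves (i).

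Define $\omega$ by $\sqrt m\,\omega=\E[w|\rho,x,g]$. By Lemma \ref{lem:Lambda}(iii), $\sqrt{m_k}\,\xi$ is bounded in $L^3$. So the products in (ii) are uniformly integrable, and (ii) follows.

\emph{Step 4: closedness.} Let $G(\mu,x)$ be a smooth function of $x$ and of finitely many Fourier coefficients of $\mu$. Let $F$ be a test function whose window contains $0$, $i\pm1$ and $j\pm1$. At finite $N$ and for fixed $k$, put $\Phi=G(\mu^N,x_k)F(\tau_kg)$. Then
\[
 \int\omega_{k+i}\,(D_{k+j}^*\Phi)\,f\dd\nu_N=N^2\int(D_{k+j}D_{k+i}f)\,\Phi\dd\nu_N
\]
is symmetric in $i$ and $j$. We have $D_{k+j}G=O(1/N)$. On the support of $F(\tau_kg)$, the mobility $m_{k+i}$ is bounded above and below, and $x_{k+i}-x_k=O(1/N)$. Average over $k$, shift $k$ by $i$, and apply (ii). The left-hand side converges to $\E\big[G\,\pi_{\rho(x)}[(\omega\circ\tau_i)D_j^*F]\big]$, which is therefore symmetric in $i$ and $j$. Countably many $G$ and $F$ suffice, and the condition that the window contains $0$ is removed by shift invariance. So $\omega$ is almost surely closed.

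\emph{Step 5: the mean.} Regard $\Lambda_kN^2\Delta\Lambda_k$ as a step function of $y=k/N$. By Lemma \ref{lem:Lambda}(i) and (ii), it is bounded in $L^{3/2}$, jointly in $y$ and the configuration. Use a Skorokhod representation in which $(X^N,\Lambda^N)$ converges almost surely, and let $Z$ be a weak limit of these step functions. On the event that $R>\delta$ on a closed interval, test with $\varphi/\Lambda^N$, where $\varphi$ is smooth and supported in that interval, and sum by parts. This shows that $R\in W^{2,3/2}_{\rm loc}(\{R>0\})$ and $Z=a^2RR''$. Hence, for continuous $G=G(\mu^N,x_k)$ and $\vartheta\in C_c((0,\infty))$,
\begin{equation}\label{eq:mean1}
 \E\big[G\,\vartheta(\Lambda_k)N^2\Delta\Lambda_k\big]\to a\,\E\big[G\,\vartheta(aR(y))R''(y)\big].
\end{equation}
On the other hand, Steps 1 and 3 give
\begin{equation}\label{eq:mean2}
 \E\big[G\,\vartheta(\Lambda_k)\omega_k\big]\to\E\big[G\,\vartheta(a\rho(x))\,\pi_{\rho(x)}[\omega]\big].
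\end{equation}
By Lemma \ref{lem:Lambda}(i), the left-hand sides differ by $\E[(G-\E[G|\mathcal F])\vartheta(\Lambda_k)\omega_k]$. Knowledge of $(\check g,\bar x)$ determines all positions up to $C\sigma$. So $|G-\E[G|\mathcal F]|$ tends to zero with $\sigma$, uniformly in $N$. Moreover,
\[
 \limsup_N\big(\E|\vartheta(\Lambda_k)\omega_k|\big)^2\le CI\lim_N\E[\vartheta(\Lambda_k)^2g_k^2]=CI\,\E[\vartheta(a\rho(x))^2g_0^2],
\]
which is finite and independent of $\sigma$. Hence the limits in \eqref{eq:mean1} and \eqref{eq:mean2} agree.

Since $\partial_y=\rho^{-1}\partial_x$, we have $R''(y)=(\log\rho)''(x)/\rho(x)$. This proves the formula for the mean of $\omega$. The bound on $\E[\dis(\rho)]$ follows from (ii) and Lemma \ref{lem:kappa}(i).
\end{proof}

\subsection{Corrected test functions}
For a continuous function $V$ on $\Omega_N$, define
\[
 \|V\|_N=\sup_{f\text{ state}}\frac{\big|\int Vf\dd\nu_N\big|}{1+I_N(f)} .
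\]

\begin{proposition}\label{prp:corrector}
There are linear maps $\Phi_N:C^\infty(\T)\to C^\infty(\Omega_N)$ with the following properties as $N\to\infty$, uniformly in $\varphi\in\mathcal B$.
\begin{enumerate}[(i)]
\item $\sup_{\Omega_N}\big|\Phi_N[\varphi]-\langle\varphi,\mu^N\rangle\big|\to0$.
\item $\big\|L_N\Phi_N[\varphi]-B(K_\eps*\mu^N,\varphi)\big\|_N\le Ce(\eps)+o(1)$ for each $\eps\in\{1,\frac12,\frac13,\dots\}$.
\item $\big\|N\Gamma_N(\Phi_N[\varphi])-\kappa\langle\varphi''^2,\mu^N\rangle\big\|_N\to0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $F\in\test$ and $\delta>0$. Shifting the summands of $F$ does not change $\dn F$, so we assume that all their windows contain $0$. The numbers $r_i=(K_\delta*\mu^N)(x_i)$ lie in a fixed compact subset of $(0,\infty)$. Put
\[
 \Phi=\langle\varphi,\mu^N\rangle+N^{-3}\sum_{i=1}^N\varphi''(x_i)F^{(r_i)}(\tau_ig),\qquad\xi_k=N^3D_k\Phi .
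\]
The correction is $O(N^{-2})$. For every state,
\begin{equation}\label{eq:LG}
 \E[L_N\Phi]=-\E[m_k\omega_k\xi_k],\qquad\E[N\Gamma_N(\Phi)]=\E[m_k\xi_k^2].
\end{equation}
We have $\sum_i(|D_kx_i|+|D_kr_i|)\le C/N$. If $D_k$ acts non-trivially on the gaps in the $i$th summand, then $|x_i-x_k|\le C(1+g_k)/N$. By Taylor's formula,
\[
 \xi_k=\varphi''(x_k)\,\big(g_0+\dn F^{(r_k)}\big)(\tau_kg)+O\big((1+g_k^2)/N\big).
\]
The remainder has $m_k$-weighted mean square at most $CN^{-2}\E[g_k^{-2}+g_k^2]\le C(1+I_N^{1/2})/N$. By Lemma \ref{lem:Lambda}(iii), both expressions in \eqref{eq:LG} are bounded by $C(1+I_N^{3/4})$. So sequences of states with $I_N\to\infty$ do not contribute to the limits of the norms in (ii) and (iii).

We may thus assume that $I_N(f_N)\to I<\infty$, that Proposition \ref{prp:twoscale} applies, and that the functions $\varphi$ converge in $C^2$. Put
\[
 \eta=\eta(F,\delta)=\sup_{\dis(\rho)<\infty}\frac{\int\big(\kappa_F(\rho/\rho^\delta)-\kappa\big)\rho\dd x}{1+a^2\kappa\,\dis(\rho)} .
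\]
By Proposition \ref{prp:twoscale}, \eqref{eq:scale} and Lemma \ref{lem:kappa}(i),
\begin{align*}
 \big|\lim\E[L_N\Phi]-\E[B(\rho,\varphi)]\big|&\le\sqrt I\,\sqrt{\eta(1+I)},\\
 \big|\lim\E[N\Gamma_N(\Phi)]-\kappa\,\E\langle\varphi''^2,\rho\rangle\big|&\le\eta(1+I).
\end{align*}
The map $\mu\mapsto B(\mu^\eps,\varphi)$ is bounded and continuous, and $\E|B(\rho^\eps,\varphi)-B(\rho,\varphi)|\le Ce(\eps)(1+I)$ by Lemma \ref{lem:D}(iv). For this choice of $\Phi$, the upper limits of the norms in (ii) and (iii) are therefore at most $\sqrt\eta+Ce(\eps)$ and $\eta$. The constant $C$ does not depend on $F$ or $\delta$.

The number $\eta$ can be made arbitrarily small. First choose $F$ with $\kappa_F(1)$ close to $\kappa$. The function $\kappa_F$ is bounded and continuous, and $\|\rho^\delta-\rho\|_\infty\to0$ uniformly on sublevel sets of $\dis$. Hence $\limsup_{\delta\to0}\eta(F,\delta)\le\kappa_F(1)-\kappa$. Finally, take $(F_j,\delta_j)$ with $\eta(F_j,\delta_j)\to0$, and let $j=j(N)$ tend to infinity sufficiently slowly.
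\end{proof}

\section{Passage to the limit}\label{sct:limit}
\subsection{Path measures of bounded entropy}\label{sct:paths}
The operator $L_N$ has smooth coefficients in $\Omega_N$ and is elliptic along the level sets of $\bar x$. The diffusion, killed at the first collision, corresponds to the closure of $\int\Gamma_N\dd\nu_N$ on $C_c^\infty(\Omega_N)$. Let $\vartheta$ be a smooth function that vanishes near $0$ and equals one on $[1,\infty)$. The functions $\prod_k\vartheta(g_k/\delta)$ tend to one as $\delta\to0$, and their energy is $O(\delta^{a-4})$. So the constant $1$ lies in the form domain and has energy zero. Consequently there are no collisions, and $\nu_N$ is reversible; see \cite[Section 1.6]{FOT}.

For $\varphi\in C^\infty([0,T]\times\T)$, It\^o's formula shows that
\[
 M_t^\varphi=\Phi_N[\varphi_t](x(t))-\Phi_N[\varphi_0](x(0))-\int_0^t\big(\Phi_N[\partial_s\varphi_s]+L_N\Phi_N[\varphi_s]\big)(x(s))\dd s
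\]
is a continuous local martingale under $\PP_N$, with $\langle M^\varphi\rangle_t=2\int_0^t\Gamma_N(\Phi_N[\varphi_s])\dd s$.

\begin{proposition}\label{prp:paths}
Let $\QQ_N$ be path measures whose relative entropy with respect to $\PP_N$ is at most $C_0N$. Then the laws of $(\mu^N_t)$ under $\QQ_N$ are tight. If they converge along a subsequence to the law of $\mu$, then $\E\int_0^T\dis(\mu_t)\dd t<\infty$. Moreover, jointly in law with $\mu^N\to\mu$,
\[
 M_T^\varphi\to\ell(\mu,\varphi),\qquad N\langle M^\varphi,M^\psi\rangle_T\to2\kappa\int_0^T\langle\varphi_t''\psi_t'',\mu_t\rangle\dd t
\]
for any finite collection of smooth $\varphi,\psi$.
\end{proposition}
\begin{proof}
By \eqref{eq:mob}, $\Gamma_N(\langle\varphi,\mu^N\rangle)\le C\|\varphi''\|_\infty^2/N$ for $\varphi\in C^\infty(\T)$. By reversibility, the increments of $\langle\varphi,\mu_t^N\rangle$ are averages of the increments of a forward and a backward martingale \cite{LZ}, and the brackets of both grow at rate at most $C_\varphi/N$. Hence
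\[
 \PP_N\Big(\sup_{|t-s|\le\delta}|\langle\varphi,\mu_t^N-\mu_s^N\rangle|>\gamma\Big)\le C\delta^{-1}e^{-c_\varphi N\gamma^2/\delta}.
\]
Tightness follows from the entropy inequality $\QQ_N(A)\le(C_0N+\log2)/\log(1+1/\PP_N(A))$.

Next, let $V$ be continuous on $[0,T]\times\Omega_N$ with $\sup_t\|V_t\|_N\le\eta$. This means that
\[
 \pm\frac N{4\eta}\int V_t\psi^2\dd\nu_N-\int\Gamma_N(\psi)\dd\nu_N\le\frac N4\int\psi^2\dd\nu_N\qquad\text{for all }\psi\in C_c^\infty(\Omega_N).
\]
Apply the Feynman--Kac formula to the process killed on leaving $\{\min_kg_k>\delta\}$, where $V$ is bounded, and let $\delta\to0$. We find that the $\PP_N$-expectation of $\exp(\pm\frac N{4\eta}\int_0^TV_t\dd t)$ is at most $e^{NT/4}$. By the entropy inequality,
\begin{equation}\label{eq:FK}
 \E_{\QQ_N}\Big|\int_0^TV_t(x(t))\dd t\Big|\le(T+4C_0+4)\sup_t\|V_t\|_N .
\end{equation}

Since $\dis$ is lower semi-continuous, there are bounded continuous functions $0\le\dis_j\uparrow\dis$. Proposition \ref{prp:twoscale}(iii) gives $\limsup_N\|\dis_j(\mu^N)\|_N\le1/(a^2\kappa)$. So \eqref{eq:FK} and monotone convergence yield $\E\int_0^T\dis(\mu_t)\dd t<\infty$.

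The convergence of the brackets follows from \eqref{eq:FK}, Proposition \ref{prp:corrector}(iii) and polarization. Let $\ell_\eps$ be defined as in \eqref{eq:ell}, with $B(\mu_t^\eps,\varphi_t)$ in place of $B(\mu_t,\varphi_t)$. It is a continuous function of the curve. By \eqref{eq:FK}, Proposition \ref{prp:corrector}(i), (ii) and Lemma \ref{lem:D}(iv),
\[
 \limsup_N\E_{\QQ_N}\big|M_T^\varphi-\ell_\eps(\mu^N,\varphi)\big|+\E\big|\ell_\eps(\mu,\varphi)-\ell(\mu,\varphi)\big|\le C_\varphi e(\eps).
\]
Letting $\eps\to0$ gives the convergence of $M_T^\varphi$.
\end{proof}

\begin{lemma}[Initial laws]\label{lem:initial}
For each smooth positive probability density $\rho$, there are probability densities $f_N^\rho$ with respect to $\nu_N$ such that
\[
 \log f_N^\rho=aN\langle\log\rho,\mu^N\rangle+O(1)\quad\text{uniformly on }\Omega_N,
\]
and such that $\mu^N\to\rho$ in probability under $f_N^\rho\nu_N$.
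\end{lemma}
\begin{proof}
Under $\nu_N$ the gaps are normalized independent Gamma variables, so $\mu^N$ tends to Lebesgue measure. Let $Y$ be a primitive of $\rho$, and let $f_N^\rho\nu_N$ be the image of $\nu_N$ under $x_j\mapsto Y^{-1}(x_j)$. Then $\mu^N\to\rho$, and
\[
 f_N^\rho=\prod_{j=1}^N\rho(x_j)\Big(\frac{Y(x_{j+1})-Y(x_j)}{x_{j+1}-x_j}\Big)^{a-1}.
\]
The logarithm of the quotient is $\log\rho(x_j)+O(x_{j+1}-x_j)$, and the distances add up to one.
\end{proof}

\subsection{Hydrodynamic limit}
\begin{proof}[Proof of Theorem \ref{thm:hydro}]
Proposition \ref{prp:paths} applies to $\QQ_N=f_N(x(0))\PP_N$. Under $\QQ_N$, each $M^\varphi$ is still a local martingale, and its bracket tends to zero in probability. So every limit point $\mu$ satisfies $\ell(\mu,\varphi)=0$ almost surely. This holds simultaneously for a countable dense set of functions $\varphi$, and then for all. Thus $\mu$ is almost surely a weak solution of \eqref{eq:limit} with datum $\rho_0$. By Lemma \ref{lem:unique} it is deterministic, and the whole sequence converges in probability.

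If $\ent(\rho_0)<\infty$, use Lemma \ref{lem:initial} for $\rho_0^\eps$. The entropy per particle tends to $a\ent(\rho_0^\eps)\le a\ent(\rho_0)$. Letting $\eps=\eps(N)$ tend to zero slowly gives admissible initial laws.
\end{proof}

\subsection{Large deviations}
\begin{proof}[Proof of Theorem \ref{thm:ldp}]
The rate function is good by Lemma \ref{lem:rate}. For a smooth positive probability density $\bar\rho$ and a smooth $\varphi$, put
\[
 Z_N=\frac1N\log f_N^{\bar\rho}(x(0))+M_T^\varphi-\frac N2\langle M^\varphi\rangle_T .
\]
Then $\E_{\PP_N}[e^{NZ_N}]\le1$. In the situation of Proposition \ref{prp:paths}, $Z_N$ converges in law to
\[
 Z(\mu)=a\langle\log\bar\rho,\mu_0\rangle+\ell(\mu,\varphi)-\kappa\int_0^T\langle\varphi_t''^2,\mu_t\rangle\dd t .
\]
By the variational formula for the entropy and by \eqref{eq:dual}, the supremum of $Z(\mu)$ over all $(\bar\rho,\varphi)$ equals $\rate(\mu)$ whenever $\int_0^T\dis(\mu_t)\dd t<\infty$. A fixed countable family of pairs suffices.

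\emph{Upper bound.} Let $\mathcal C$ be a closed set of curves, and suppose that $\frac1N\log\PP_N(\mu^N\in\mathcal C)\to-\lambda>-\infty$ along a subsequence. Proposition \ref{prp:paths} applies to $\QQ_N=\PP_N(\,\cdot\,|\mu^N\in\mathcal C)$. Let $\mu$ be a limit point. By Chebyshev's inequality, $\QQ_N(Z_N>\lambda+\gamma)\to0$ for each $\gamma>0$. So $Z(\mu)\le\lambda$ almost surely, for each pair $(\bar\rho,\varphi)$. Hence, almost surely, $\rate(\mu)\le\lambda$ and $\mu\in\mathcal C$. This gives $\inf_{\mathcal C}\rate\le\lambda$.

\emph{Lower bound.} By Lemma \ref{lem:rate}, it suffices to consider an open neighborhood $\mathcal O$ of a smooth positive curve $\rho$. Take $\bar\rho=\rho_0$, and let $\varphi$ be a smooth solution of the elliptic equation
\[
 2\kappa(\rho\varphi'')''=\partial_t\rho+a\kappa\,Q(\rho)'' .
\]
It exists because the right-hand side has mean zero. Fix $K>2\kappa T\|\varphi''\|_\infty^2$. Let $\tau$ be the minimum of $T$ and the first time at which $N\langle M^\varphi\rangle$ reaches $K$. Let $Z_N^\tau$ be defined like $Z_N$, with $M^\varphi$ stopped at $\tau$. By Novikov's criterion, $\QQ_N=e^{NZ_N^\tau}\PP_N$ is a probability measure. By Girsanov's theorem, its relative entropy is at most $CN+NK/2$. Proposition \ref{prp:paths} applies and shows that $\QQ_N(\tau=T)\to1$.

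For each smooth $\psi$, the process $M^\psi_t-N\langle M^\psi,M^\varphi\rangle_{t\wedge\tau}$ is a local martingale under $\QQ_N$, and its bracket tends to zero. So every limit point satisfies
\[
 \ell(\mu,\psi)=2\kappa\int_0^T\langle\varphi_t''\psi_t'',\mu_t\rangle\dd t,\qquad\mu_0=\rho_0 .
\]
Thus $\mu$ and $\rho$ both solve the equation of Lemma \ref{lem:unique} with $H=2\kappa\varphi''$, and therefore $\mu=\rho$. Consequently, $\mu^N\to\rho$ and $Z_N^\tau\to Z(\rho)\le\rate(\rho)$ in $\QQ_N$-probability. For every $\gamma>0$,
\[
 \PP_N(\mu^N\in\mathcal O)\ge e^{-N(\rate(\rho)+\gamma)}\,\QQ_N\big(\mu^N\in\mathcal O,\ Z_N^\tau\le\rate(\rho)+\gamma\big),
\]
and the last probability tends to one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:short}]
Every curve from $\rho_0$ to $\rho_1$ on $[0,T]$ has $T\act\ge\dst(\rho_0,\rho_1)^2$. The other terms in \eqref{eq:rate} are non-negative, so $4\kappa T\,\rate_T\ge\dst^2$.

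Conversely, take a connecting curve on $[0,1]$ with $\act^{1/2}\le\dst+\eps$, and convolve it with $K_\eps$. This does not increase the action, and it makes $\dis$ bounded along the curve. Join the new end points $\rho_i^\eps$ to $\rho_i$ along the heat flow. On a unit time interval, each of these two pieces has action at most $\eps^2$, and $\dis$ is bounded along them by Lemma \ref{lem:D}(iii). Concatenate the three pieces on $[0,T]$, with durations proportional to $\eps$, $\dst+\eps$ and $\eps$. The resulting curve has $T\act\le(\dst+3\eps)^2$, and the other terms in \eqref{eq:rate} stay bounded as $T\downarrow0$. Hence $\limsup_{T\downarrow0}4\kappa T\,\rate_T\le(\dst+3\eps)^2$ for every $\eps>0$.
\end{proof}

\end{document}
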